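\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\def\lra{\longrightarrow}
\def\ov#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\cC{\mathcal C}\def\cK{\mathcal K}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cI{\mathcal I}\def\bG{\mathbf G}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\io{\iota}
\def\ka{\kappa}\def\la{\lambda}\def\si{\sigma}\def\om{\omega}\def\ve{\varepsilon}
\def\De{\Delta}\def\Ga{\Gamma}\def\La{\Lambda}\def\Si{\Sigma}\def\Om{\Omega}
\def\dbar{\bar\partial}\def\eset{\emptyset}
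\def\PD{\textnormal{PD}}\def\SO{\textnormal{SO}}\def\rk{\textnormal{rk}\,}
\def\Nm{\textnormal{Nm}}\def\pr{\textnormal{pr}}\def\codim{\textnormal{codim}}

\begin{document}

\title{Real Curves in Calabi-Yau Threefolds and\\ the Real Integral Hodge Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove the real integral Hodge conjecture for all real Calabi-Yau threefolds,
answering a question of Benoist and Wittenberg.
In the simply connected case, we also construct smooth real curves with prescribed
homology class, genus, and real link, for large degrees and for genera comparable
to the square of the degree.
On every smooth real quintic threefold, smooth real curves realize asymptotically all
pairs of degree and genus allowed by the Castelnuovo bound.
This includes pairs for which the real Gromov-Witten invariants are predicted to vanish.
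The curves lie on real surfaces in Noether-Lefschetz loci.
The main step is to show that Green's infinitesimal criterion for these loci holds for
classes reversed by the real structure.
We deduce this from the Ax-Schanuel theorem for variations of Hodge structure.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

Signed counts are a basic tool for showing that a real variety contains real curves.
They were introduced in genus~0 by Welschinger~\cite{Wel}.
Georgieva and Zinger~\cite{GZ} constructed them in all genera for many targets,
the quintic threefold among them.
A nonzero count forces a moduli space of stable real maps to be nonempty.
On a Calabi-Yau threefold, it does not by itself produce an embedded curve,
and it does not prescribe the real locus.
The counts also vanish frequently.
For the odd-dimensional projective spaces, this happens whenever the degree and the genus
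have the same parity \cite[Proposition~2.4]{GZ};
the same is predicted for the quintic in~\cite{Wal}.
Two existence problems thus remain:
\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item\label{class_it} determine the homology classes carried by real algebraic curves;
\item\label{curve_it} determine which combinations of a homology class, a genus, and a real locus
are realized by a single smooth real curve.
\end{enumerate}

We solve~\ref{class_it} for all real Calabi-Yau threefolds; see Theorem~\ref{IHC_thm}.
We then address~\ref{curve_it} in the simply connected case.
In a range where the degree is large and the genus is comparable to its square,
there is no obstruction beyond the evident topological one; see Theorem~\ref{curves_thm}.
For the quintic, we obtain almost all degrees and genera that a complex curve could have;
see Theorem~\ref{quintic_thm}.
For example, every link in the real locus of every smooth real quintic threefold is
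a limit of real loci of smooth algebraic curves.

\subsection{Terminology and conventions}
\label{term_subs}

A \textsf{real projective manifold} $(X,\phi)$ is a connected smooth complex projective variety~$X$
with an anti-holomorphic involution~$\phi$.
Equivalently, it is the set of complex points of a smooth projective geometrically connected
variety over~$\R$.
Its \textsf{real locus} is the fixed locus~$X^{\phi}$.
A subvariety or a cycle is \textsf{real} if it is preserved by~$\phi$.
We call a projective threefold \textsf{Calabi-Yau} if its canonical bundle~$K_X$ is trivial;
no condition on the fundamental group is implied.

We follow~\cite{GZ} for the topological notions, but allow disconnected domains.
Thus, a \textsf{symmetric surface} $(\Si,\tau)$ consists of a closed oriented surface and
an involution reversing its orientation, and a \textsf{real map} is
a smooth map $u\colon\Si\to X$ with $u\circ\tau=\phi\circ u$.
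A \textsf{real bundle pair} is a complex vector bundle~$E$ together with an anti-linear involution
covering~$\phi$. Its fixed part~$E^{\phi}$ is a real vector bundle over the real locus.
A holomorphic line bundle is \textsf{defined over~$\R$} if it is equipped with
an anti-holomorphic involution of this kind.
A smooth connected real curve~$C$ is \textsf{non-separating} if $C-C^{\phi}$ is connected.
A \textsf{link} is a closed, possibly empty, one-dimensional submanifold of~$X^{\phi}$.
The set of links carries the $C^{\infty}$-topology.

Let $G=\{1,\phi\}$ and let $\Z(k)$ be the group~$\Z$ on which $\phi$ acts by~$(-1)^k$.
A real algebraic cycle of codimension~$k$ has an \textsf{equivariant class} in
the Borel cohomology group $H^{2k}_G(X;\Z(k))$; see \cite[Section~1]{BW1}.
For a real curve~$C$, this class determines both $[C]\in H_2(X;\Z)$
and $[C^{\phi}]\in H_1(X^{\phi};\Z_2)$.

\subsection{Existence theorems for real curves}
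\label{main_subs}

\begin{dfn}[\cite{BW1}]\label{Hodge_dfn}
Let $(X,\phi)$ be a real projective threefold.
An element of $H^4_G(X;\Z(2))$ is a \textsf{real Hodge class} if its image in $H^4(X;\C)$
is of type~$(2,2)$ and its restriction to every point of~$X^{\phi}$ vanishes.
\end{dfn}

The equivariant class of a real algebraic 1-cycle is a real Hodge class.
The converse is the \textsf{real integral Hodge conjecture} for~$(X,\phi)$;
its analogues for divisors and 0-cycles always hold.
Benoist and Wittenberg ask in \cite[Section~2]{BW1} whether it holds for
the Calabi-Yau and the uniruled threefolds.

\begin{thm}\label{IHC_thm}
Let $(X,\phi)$ be a real projective threefold which is Calabi-Yau or uniruled.
Then every real Hodge class on~$(X,\phi)$ is the equivariant class of a real algebraic 1-cycle.
\end{thm}

Some hypothesis on~$X$ is needed, as the real integral Hodge conjecture fails in general;
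see \cite[Section~4]{BW1}.
We next turn to~\ref{curve_it}.

\begin{dfn}\label{adm_dfn}
Let $\La\subset X^{\phi}$ be a link.
A class $B\in H_2(X;\Z)$ is \textsf{$\La$-admissible} if there is a real map
$u\colon(\Si,\tau)\to(X,\phi)$ such that
$$u_*[\Si]=B \qquad\hbox{and}\qquad u_*[\Si^{\tau}]=[\La]\in H_1(X^{\phi};\Z_2).$$
\end{dfn}

The class of a smooth real curve with real locus close to~$\La$ is $\La$-admissible.
For an ample line bundle~$H$ defined over~$\R$, let
$$\cC_H=\big\{\PD\big(c_1(H)\cup a\big)\colon
a~\hbox{is a K\"ahler class on}~X,~\phi^*a=-a\big\}\subset H_2(X;\R).$$
If $X$ is a simply connected Calabi-Yau threefold, then $h^{2,0}(X)=0$ and
$\cC_H$ is an open cone in the $(-1)$-eigenspace of~$\phi_*$.
If in addition $b_2(X)=1$, it consists of all classes of positive degree.

\begin{thm}\label{curves_thm}
Let $(X,\phi)$ be a simply connected real Calabi-Yau threefold with $X^{\phi}\neq\eset$,
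$\cN$ be a neighborhood of a link $\La\subset X^{\phi}$ in the space of links,
and $\cK\subset\cC_H$ be a compact subset.
Then there exists $c>0$ with the following property.
For every $\ve>0$, there exists $t_0$ so that for all $t\ge t_0$,
all $\La$-admissible classes~$B$ with image in~$t\cK$, and all integers~$g$ with
$$\ve t^2\le g\le ct^2,$$
$X$ contains a smooth connected non-separating real curve~$C$ of genus~$g$
with $[C]=B$ and $C^{\phi}\in\cN$.
\end{thm}

In the notation of~\cite{GZ}, the moduli space $\mathfrak{M}_{g,0}(X,B;J)^{\phi,\tau}$ for
the given complex structure~$J$ then contains an embedding.
Here $\tau$ is the non-separating involution in genus~$g$ with as many fixed circles as
$\La$ has components.

\begin{thm}\label{quintic_thm}
Let $X\subset\P^4$ be a smooth quintic threefold defined by a real equation.
For every $\ve>0$, there exists $d_0$ so that $X$ contains a smooth connected real curve
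of degree~$d$ and genus~$g$ whenever
$$d\ge d_0 \qquad\hbox{and}\qquad \ve d^2\le g\le\Big(\frac1{10}-\ve\Big)d^2.$$
\end{thm}

The constant $1/10$ is optimal: every complex curve in~$X$ satisfies the Castelnuovo bound
$g\le(d^2+5d+10)/10$; see~\cite{LR}.
Among the pairs $(d,g)$ with $d\le D$ that satisfy this bound,
the proportion realized by smooth real curves thus tends to~1 as $D\to\infty$.

These are existence theorems.
They do not compute any real Gromov-Witten invariant or show that one is nonzero.
The thresholds $t_0$ and $d_0$ are not effective,
and Theorems~\ref{curves_thm} and~\ref{quintic_thm} say nothing about curves of bounded genus.

\subsection{Earlier results and sources of the ideas}
\label{prev_subs}

The complex analogue of Theorem~\ref{IHC_thm} is due to Voisin~\cite{Voisin};
see~\cite{Totaro} for the Calabi-Yau threefolds with $h^{2,0}\neq0$.
We follow her plan of lifting a class to an ample surface and moving the surface
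until the lift is of type~$(1,1)$.
It rests on Green's infinitesimal criterion \cite{CHM}, \cite[Section~5.3]{VoisinBook}.
The real form of this criterion is due to Benoist~\cite{Benoist},
who verified it for certain double planes.
Theorem~\ref{IHC_thm} is proved in~\cite{BW2} for conic bundles,
for Fano threefolds without real points, and for many del Pezzo fibrations.
For abelian threefolds, it is proved modulo torsion in~\cite{dGF}.
The recent preprints \cite{DGX,Wu} establish approximation theorems for sections of
rationally connected fibrations over complex and real curves.
Their consequences overlap with the uniruled case of Theorem~\ref{IHC_thm},
for which we claim no priority.
Such methods need free rational curves, and a Calabi-Yau threefold has none.
To our knowledge, Theorem~\ref{IHC_thm} was open even for the quintic.

Problem~\ref{curve_it} is a real version of Halphen's problem, which was solved for
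complex curves in~$\P^3$ in~\cite{GP}.
Isolated complex curves of low genera in general Calabi-Yau complete intersections
are constructed in~\cite{Knutsen}.
The relation between algebraic homology classes and the approximation of loops goes back to~\cite{AK}.

The use of the Ax-Schanuel theorem of~\cite{BT} to produce complex Hodge loci is due to
Eterovi\'c and Scanlon~\cite{ES} and to Khelifa and Urbanik~\cite{KU}; see also~\cite{BKU}.
Proposition~\ref{dim_prp} is a form of their argument.
Our observation is that its conclusion survives the restriction to the proper subspace
containing the classes of real curves.
The Mumford-Tate argument in Lemma~\ref{CYlarge_lmm} is in the spirit of \cite{DeligneK3,Schoen}.
The sections in Lemma~\ref{sections_lmm} are holomorphic relatives of those in~\cite{AGM}.

\section{Examples and applications}
\label{appl_sec}

If $X$ is simply connected and $X^{\phi}\neq\eset$, the $\La$-admissible classes form
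one coset of $(1-\phi_*)H_2(X;\Z)$; see Lemma~\ref{adm_lmm}.
This coset meets $t\cK$ for all large~$t$ if $\cK$ has nonempty interior in~$\cC_H$.
Theorem~\ref{curves_thm} thus gives the first statement below.
The second one follows from Theorem~\ref{IHC_thm}: by \cite[Theorem~B]{BW1},
it is equivalent to the real integral Hodge conjecture for~$(X,\phi)$.

\begin{crl}\label{links_crl}
Let $(X,\phi)$ be a simply connected real Calabi-Yau threefold.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item If $X^{\phi}\neq\eset$, every link in~$X^{\phi}$ is a $C^{\infty}$-limit of real loci
of smooth connected real curves in~$X$.
In particular, every class in $H_1(X^{\phi};\Z_2)$ is algebraic.
\item If $X^{\phi}=\eset$, $X$ contains a geometrically irreducible real curve of even geometric genus.
\end{enumerate}
\end{crl}

\begin{eg}
Let $X\subset\P^4$ be a smooth real quintic.
A degree~$d$ is $\La$-admissible if and only if it is congruent modulo~2 to the class of~$\La$
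in $H_1(\R\P^4;\Z_2)=\Z_2$.
For all large~$d$ of this parity and all $g$ between $\ve d^2$ and~$cd^2$, the link~$\La$ is
isotopic to the real locus of a smooth real curve of degree~$d$ and genus~$g$.
The parity of $d-g$ plays no role.
\end{eg}

\begin{eg}
Theorem~\ref{IHC_thm} applies to all real abelian threefolds and their torsors.
It thus removes the words ``modulo torsion'' from the main result of~\cite{dGF}.
\end{eg}

Our main step also gives a complete real analogue of the density theorem of~\cite{CHM}.
Let $h_d=d(2d^2-6d+7)/3$ be the Hodge number~$h^{1,1}$ of a smooth surface of degree~$d$ in~$\P^3$.

\begin{prp}\label{P3_prp}
Let $d\ge4$ and $\mathcal U$ be a connected component of the space of smooth real surfaces
of degree~$d$ in~$\P^3$. Denote by~$\chi$ the Euler characteristic of their real loci.
If $\chi=h_d$, every surface in~$\mathcal U$ has Picard number~1 over~$\R$.
Otherwise, the surfaces with Picard number at least~2 over~$\R$ are dense in~$\mathcal U$.
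\end{prp}

This proposition is proved at the end of Section~\ref{submer_subs}.

\section{Outline of the proofs}
\label{outline_sec}

\subsection{The Noether-Lefschetz problem}

Let $S\subset X$ be a smooth very ample surface, $V$ be its vanishing cohomology, and $p=\dim V^{2,0}$.
A real class $\la\in V_{\R}$ is of type~$(1,1)$ on a nearby surface if and only if $p$ periods vanish.
If $X$ is Calabi-Yau, the linear system of~$S$ also has dimension~$p$.
Green's criterion asks for one~$\la$ at which these equations are solved transversally.
All classes in an open cone then become of type~$(1,1)$ on nearby surfaces,
and an open cone meets every coset of a lattice.

Voisin verifies the criterion for a general element of~$V^{1,1}$.
The class of a real curve lies in the $(-1)$-eigenspace~$V^-$ of~$\phi^*$.
This is a proper subspace, and transversality could a priori fail on all of it.
We therefore first prove a weaker statement for {\it every} nonzero~$\la$:
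at a very general surface, the solution set has the expected dimension
(Proposition~\ref{dim_prp}).
This statement can be restricted to~$V^-$.
It then yields transversality at a general real point (Proposition~\ref{submer_prp}).
The only condition on~$S$ is that $V^-$ contain a class of negative square.
We are thus free to choose~$S$ so that its real locus passes near a given link,
which is what is needed to lift a real Hodge class to~$S$ (Lemmas~\ref{surf_lmm} and~\ref{lift_lmm}).

\subsection{The degree-genus problem}

The class of a curve in~$S$ is the sum of a class restricted from~$X$ and a vanishing class~$w$.
The first summand is determined by the class of the curve in~$X$.
The genus then prescribes~$w^2$.
We need to solve this quadratic equation in a coset of a lattice, with~$w$ pointing in
a direction where Green's criterion holds.
The circle method reduces this to congruences, which we solve using explicit vanishing cycles.
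A very general surface has no curves that pair nontrivially with~$V$,
so the resulting classes are very ample.
Finally, H\"ormander's estimate provides sections with a prescribed real zero locus
(Lemma~\ref{sections_lmm}).

\section{Notation and background}
\label{prelim_sec}

\subsection{Rank 1 real bundle pairs}
\label{RBP_subs}

Let $(S,\phi)$ be a real projective surface.
The rank~1 real bundle pairs over it are classified by $H^2_G(S;\Z(1))$; see~\cite{Kahn}.
The map to $H^2(S;\Z)$ is the first Chern class.
If $E$ is a complex line bundle with $c_1(E)=\ga$, the \textsf{norm} $\Nm(\ga)$ is
the real bundle pair $E\otimes\phi^*\ov{E}$.
Its first Chern class is $\ga-\phi^*\ga$, and its fixed part is trivial.
In cohomological terms, $\Nm$ is the transfer homomorphism,
and so it commutes with equivariant push-forwards.
We use the following facts.
\begin{enumerate}[label=(R\arabic*),leftmargin=*]

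\item\label{Lef_it} A rank~1 real bundle pair with $c_1$ of type~$(1,1)$ is isomorphic to
a holomorphic line bundle defined over~$\R$.
Its class in $H^2_G(S;\Z(1))$ is then the equivariant class of a real divisor.
This is Krasnov's real Lefschetz theorem; see \cite[Section~2]{BW1}.

\item\label{c1_it} If $S$ is simply connected and $S^{\phi}\neq\eset$, every
$\be\in H^2(S;\Z)$ with $\phi^*\be=-\be$ is the first Chern class of a rank~1 real bundle pair.
This follows from the Hochschild-Serre spectral sequence:
$H^1(S;\Z)=0$, and a fixed point splits off the bottom row.

\item\label{w1_it} Under the same assumptions, every class in $H^1(S^{\phi};\Z_2)$ equals
$w_1(E^{\phi})$ for some rank~1 real bundle pair~$E$; see \cite[Section~3]{BW1}.

\end{enumerate}

\subsection{Vanishing cohomology and its monodromy}
\label{van_subs}

Let $(X,\phi)$ be a real projective threefold and $L$ be a very ample line bundle defined over~$\R$.
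We also write~$L$ for its first Chern class and for the restrictions of both.
Let $U\subset|L|$ be the open subset parametrizing the smooth surfaces $\io\colon S_b\to X$.
The \textsf{vanishing cohomology} of~$S_b$ is
$$V_b=\ker\big(\io_*\colon H^2(S_b;\Z)\lra H^4(X;\Z)\big).$$
We recall its properties from \cite[Chapters~2,3,6]{VoisinBook}.
There is an orthogonal decomposition
\begin{equation}\label{split_e}
H^2(S_b;\Q)=\io^*H^2(X;\Q)\oplus V_{b,\Q}
\end{equation}
of Hodge structures.
The intersection form is positive definite on the real part of $V_b^{2,0}\oplus V_b^{0,2}$
and negative definite on the real part of~$V_b^{1,1}$.
The space $V_b^{2,0}$ consists of the residues of the 3-forms with simple poles along~$S_b$. Thus,
\begin{equation}\label{p_e}
p\equiv\dim V_b^{2,0}=h^0(K_X\otimes L)-h^0(K_X).
\end{equation}

For an irreducible closed subvariety $Y\subset U$, let $\bG_Y$ be the identity component
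of the Zariski closure of the monodromy group of $\{V_{b,\Q}\}$ over a desingularization of~$Y$.
Suppose $p\ge1$.
Since $V_{b,\Q}$ is spanned by vanishing cycles, which have square~$-2$,
the intersection form is indefinite and $\rk V_b>2p$.
The monodromy representation of~$\pi_1(U)$ is absolutely irreducible.
Its image is infinite, since otherwise it would preserve a definite form,
necessarily proportional to the intersection form.
By \cite[Th\'eor\`eme~4.4.1]{DeligneW2}, this implies that
$$\bG_U=\SO(V_{b,\Q}).$$

We call $b\in U$ \textsf{generic} if the Mumford-Tate group of $V_{b,\Q}\oplus H^3(X;\Q)$
is as large as possible in the family.
The other points locally form a countable union of proper analytic subsets.
By \cite[Proposition~7.5]{DeligneK3} and \cite[Theorem~1]{Andre},
\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item\label{MT_it} the Mumford-Tate group at a generic point contains $\bG_U\times\{1\}$;
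\item\label{normal_it} $\bG_Y$ is a normal subgroup of the Mumford-Tate group of~$V_{y,\Q}$
for a very general $y\in Y$.
\end{enumerate}
In particular, $V_{b,\Q}$ contains no nonzero class of type~$(1,1)$ if $p\ge1$ and $b$ is generic.

The involution~$\phi$ induces an anti-holomorphic involution $b\to\ov{b}$ of~$U$.
By Baire's theorem, the generic points are dense in its fixed locus~$U_{\R}$.
Given $b_0\in U_{\R}$, we denote by $\De\subset U$ a small invariant ball around~$b_0$ and
put $\De_{\R}=\De\cap U_{\R}$.
We identify $V_b$ with $V\equiv V_{b_0}$ for all $b\in\De$.
Over~$\De_{\R}$, the family of surfaces is smoothly and equivariantly trivial.
We use this to identify the equivariant cohomology groups of, and the real bundle pairs over,
these surfaces. The identifications commute with~$\io_*$. Let
$$\si=\phi^*\colon H^2(S_{b_0};\Z)\lra H^2(S_{b_0};\Z), \qquad V^-=\{v\in V\colon\si v=-v\}.$$
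The involution~$\si$ is an isometry and preserves~\eqref{split_e}.
Its $\C$-linear extension takes $V^{2,0}_{\ov{b}}$ to~$V_b^{0,2}$.
For $b\in\De_{\R}$, the space $V^-_{\R}$ is thus the sum of a positive definite subspace of
dimension~$p$ and the negative definite subspace $V^-_{\R}\cap V_b^{1,1}$.
We denote the dimension of the latter by
$$h^-(b_0)=\rk V^- -p.$$
It is positive if and only if $V^-$ contains a class of negative square.

\subsection{Functional transcendence and quadratic equations}
\label{AS_subs}

Suppose $p\ge1$.
Let $\check{D}$ be the variety of isotropic $p$-planes in~$V_{\C}$ and
$$\mathcal P\colon\De\lra\check{D}, \qquad \mathcal P(b)=V_b^{2,0},$$
be the period map.
Since $\bG_U=\SO(V_{\Q})$, the Ax-Schanuel theorem has the following special case.

\begin{thm}[{\cite[Theorem~1.1]{BT}}]\label{AS_thm}
Let $A\subset\check{D}$ be a closed algebraic subvariety and $Z$ be an irreducible component
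of $\mathcal P^{-1}(A)$.
If $\codim_{\De}Z<\codim_{\check{D}}A$, then $Z$ is contained in an irreducible closed algebraic
subvariety $Y\subset U$ with $\bG_Y\neq\bG_U$.
\end{thm}

In~\cite{BT}, $Y$ is a proper weak Mumford-Tate subvariety.
Such a subvariety is maximal among those with the same group~$\bG_Y$, and so $\bG_Y\neq\bG_U$;
see~\cite{KO}.

We also need a standard consequence of the circle method.
Let $F$ be a nondegenerate integral quadratic form in $r\ge5$ variables, $M\in\Z^+$, $y_0\in\Z^r$,
and $\mathcal B$ be a nonempty open subset of the real quadric $\{F=1\}$.
Suppose $N$ is a sufficiently large integer and the equation $F(y)=N$ has a solution
in $y_0+M\Z_{\ell}^r$ for every prime~$\ell$.
Then it has a solution $y\in y_0+M\Z^r$ with $y/\sqrt{N}\in\mathcal B$.
This is contained in the main theorem of~\cite{Sardari}.
Clearing denominators and letting~$\mathcal B$ shrink slowly, we obtain the following form.

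\begin{thm}\label{circle_thm}
Let $\Ga$ be a nondegenerate integral lattice of rank at least~5, $v\in\Ga_{\Q}$,
and $\la\in\Ga_{\R}$ with $\la^2=-1$.
Suppose $m_k\to-\infty$ are integers so that the equation
\begin{equation}\label{quad_e}
w^2=v^2+2m_k
\end{equation}
has a solution $w\in v+\Ga\otimes\Z_{\ell}$ for all~$k$ and all primes~$\ell$.
Then \eqref{quad_e} has solutions $w_k\in v+\Ga$ for all large~$k$ so that $w_k/\sqrt{-2m_k}\to\la$.
\end{thm}

Here $\Z_{\ell}$ is the ring of $\ell$-adic integers.
As a group of (co)homology coefficients, $\Z_2$ always means $\Z/2\Z$.

\section{Real Noether-Lefschetz loci}
\label{NL_sec}

We continue with the notation of Section~\ref{van_subs}.
The key result of this paper is Proposition~\ref{submer_prp} below.

\begin{dfn}\label{large_dfn}
A very ample line bundle~$L$ is \textsf{large} if $p\ge1$, $\rk V\ge5$, and
$\dim Y\le\dim U-p$ for every irreducible closed subvariety $Y\subset U$
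which contains a generic point and has $\bG_Y=\{1\}$.
\end{dfn}

\begin{prp}\label{submer_prp}
Suppose $L$ is large, $b_0\in U_{\R}$, $h^-(b_0)>0$, and $\De$ is sufficiently small. Let
$$\cI_{\R}=\big\{(b,\la)\in\De_{\R}\times V^-_{\R}\colon\la\in V_b^{1,1}\big\}.$$
Then the projection $\pr\colon\cI_{\R}\to V_{\R}^-$ is a submersion on a dense open subset
of the vector bundle~$\cI_{\R}$. This subset is invariant under rescalings of~$\la$.
\end{prp}

We give examples of large line bundles in Section~\ref{large_subs} and
prove this proposition in Section~\ref{submer_subs}.

\subsection{Large line bundles}
\label{large_subs}

\begin{lmm}\label{CYlarge_lmm}
Every very ample line bundle on a Calabi-Yau threefold is large.
\end{lmm}

\begin{proof}
By~\eqref{p_e}, $p=\dim U\ge4$; in particular, $\rk V>8$.
Suppose a generic point~$b$ lies on a positive-dimensional subvariety~$Y$ with $\bG_Y=\{1\}$.
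There is then a nonconstant morphism $T\to U$ from a smooth connected curve, with $b$ in its image,
such that the vanishing cohomology has trivial monodromy over~$T$.
Let $\ov{T}$ be the smooth completion of~$T$ and $W$ be a smooth projective completion of
the family of surfaces over~$T$ with morphisms
$$f\colon W\lra\ov{T} \qquad\hbox{and}\qquad q\colon W\lra X.$$
By the global invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{DeligneH2} and
the semisimplicity of polarized Hodge structures, there is a morphism of Hodge structures
$e\colon V_{b,\Q}\to H^2(W;\Q)$ with $e(v)|_{S_b}=v$.
For $z\in T$, the map $v\to e(v)|_{S_z}$ is the parallel transport.
It is thus an isomorphism of Hodge structures from $V_{b,\Q}$ to~$V_{z,\Q}$.
Define
$$\theta\colon H^3(X;\Q)\otimes V_{b,\Q}\lra H^1(\ov{T};\Q), \qquad
\theta(a\otimes v)=f_*\big(q^*a\cup e(v)\big).$$
This is a morphism of Hodge structures of bidegree $(-2,-2)$.

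Let $\Om$ be a holomorphic volume form on~$X$.
By~\ref{MT_it}, $\ker\theta$ is preserved by $\SO(V_{b,\Q})$ acting on the second factor.
Therefore, $\ker\theta=A\otimes V_{b,\Q}$ for some subspace $A\subset H^3(X;\Q)$.
If $\eta\in V_b^{2,0}$ is nonzero, then $\Om\otimes\eta$ is of type~$(5,0)$ and so
$\theta(\Om\otimes\eta)=0$. Thus, $\Om\in A_{\C}$ and
\begin{equation}\label{theta_e}
\theta(\Om\otimes\ov\eta)=0 \qquad\forall~\eta\in V_b^{2,0}.
\end{equation}

On the other hand, $e(\eta)$ is a holomorphic 2-form on~$W$.
The class in~\eqref{theta_e} is represented by the push-forward of $q^*\Om\wedge\ov{e(\eta)}$.
This is a closed $(1,0)$-current and hence a holomorphic 1-form on~$\ov{T}$.
Let $z\in T$ be a point where $T\to U$ is an immersion, $s\in H^0(X;L)$ be an equation of~$S_z$,
and $\dot{s}\notin\C s$ be its derivative along a tangent vector at~$z$.
Up to sign, the value of our 1-form on this vector is
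$$\int_{S_z}\zeta\wedge\ov{e(\eta)}, \qquad\hbox{where}\quad
\zeta=\textnormal{Res}_{S_z}\frac{\dot{s}\,\Om}{s}\in V_z^{2,0}-\{0\}.$$
We can choose~$\eta$ so that $e(\eta)|_{S_z}=\zeta$. The integral is then nonzero.
Since a nonzero holomorphic 1-form on~$\ov{T}$ is not exact, this contradicts~\eqref{theta_e}.
\end{proof}

\begin{lmm}\label{Ularge_lmm}
If $H$ is an ample line bundle on a projective threefold~$X$ with $K_XH^2<0$,
then $L=H^{\otimes n}$ is large for all sufficiently large~$n$.
The line bundle $\cO_{\P^3}(d)$ is large for all $d\ge4$.
\end{lmm}

\begin{proof}
By~\eqref{p_e} and Riemann-Roch, $p\to\infty$ and
$$\dim U-p=-\frac{n^2}2K_XH^2+O(1)\lra\infty.$$
For large~$n$, every smooth $S_b\in|L|$ satisfies the infinitesimal Torelli theorem~\cite{Green}:
the cup product map from $H^1(TS_b)$ to $\textnormal{Hom}(H^{2,0}(S_b),H^{1,1}(S_b))$ is injective.
Since the first summand in~\eqref{split_e} does not vary, the kernel of $\textnormal{d}\mathcal P$
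is then the kernel of the Kodaira-Spencer map.
By the normal bundle sequence, its dimension is at most $h^0(TX|_{S_b})$,
which equals $h^0(TX)$ for large~$n$.
If $\bG_Y=\{1\}$, the period map is locally constant on~$Y$ by the theorem of the fixed part.
Thus, $\dim Y\le h^0(TX)\le\dim U-p$ for large~$n$.

For $\cO_{\P^3}(d)$ with $d\ge4$, the infinitesimal Torelli theorem is classical
\cite[Section~6.3]{VoisinBook}.
In this case, $p\ge1$, $\rk V\ge21$, $h^0(T\P^3|_{S_b})=15$, and $\dim U-p=2d^2+1>15$.
\end{proof}

\subsection{Green's criterion for anti-invariant classes}
\label{submer_subs}

For $\la\in V_{\C}$, let
$$Z_{\la}=\big\{b\in\De\colon\la\cdot\eta=0~\forall\,\eta\in V_b^{2,0}\big\}.$$
If $\la\in V_{\R}$, this is the locus where $\la$ is of type~$(1,1)$.

\begin{prp}\label{dim_prp}
Suppose $L$ is large, $b\in\De$ is generic, and $\la\in V_{\R}\cap V_b^{1,1}$ is nonzero.
Then the dimension of~$Z_{\la}$ at~$b$ is at most $\dim U-p$.
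\end{prp}

\begin{proof}
We have $Z_{\la}=\mathcal P^{-1}(A)$, where $A\subset\check{D}$ consists of the isotropic $p$-planes
in~$\la^{\perp}$.
Since $\la^2<0$, the space $\la^{\perp}$ is nondegenerate. Its dimension is at least~$2p$.
The isotropic $p$-planes in a nondegenerate space of dimension $r\ge2p$ form a variety of
dimension $p(r-p)-p(p+1)/2$. Thus, $A$ has codimension~$p$.

Suppose an irreducible component~$Z$ of~$Z_{\la}$ through~$b$ has dimension greater than $\dim U-p$.
By Theorem~\ref{AS_thm}, $Z\subset Y$ with $\bG_Y\neq\bG_U$.
Since $Y$ contains the generic point~$b$, a very general point of~$Y$ is generic.
By \ref{MT_it} and~\ref{normal_it}, $\bG_Y$ is then a connected proper normal subgroup
of~$\SO(V_{\Q})$.
Since $\rk V\ge5$, it is trivial.
As $L$ is large, $\dim Z\le\dim Y\le\dim U-p$, which is a contradiction.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition~\ref{submer_prp}}}]
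The map $\eta\to-\ov{\si\eta}$ is an anti-holomorphic, fiberwise anti-linear involution
of the holomorphic bundle $V^{2,0}\to\De$ covering $b\to\ov{b}$.
By averaging a holomorphic frame which is invariant at~$b_0$, we obtain a holomorphic frame
$\eta_1,\ldots,\eta_p$ with $\eta_j(\ov{b})=-\ov{\si\eta_j(b)}$.
The holomorphic map
$$\Phi\colon\De\times V^-_{\C}\lra\C^p, \qquad
\Phi(b,\la)=\big(\la\cdot\eta_1(b),\ldots,\la\cdot\eta_p(b)\big),$$
is linear in~$\la$ and satisfies $\Phi(\ov{b},\ov\la)=\ov{\Phi(b,\la)}$.

An element $\eta\in V_{b_0}^{2,0}$ orthogonal to~$V^-_{\C}$ satisfies
$\eta=\si\eta\in V_{b_0}^{0,2}$ and is thus zero.
Therefore, $\Phi(b,\cdot)$ is surjective for $b=b_0$ and for all $b$ in a small ball~$\De$.
It follows that $\cI\equiv\Phi^{-1}(0)$ is a holomorphic vector bundle over~$\De$
of rank~$h^-(b_0)$. In particular, it is a connected complex manifold and
$$\dim\cI-\dim V^-_{\C}=\dim U-p.$$
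The fixed locus of its anti-holomorphic involution $(b,\la)\to(\ov{b},\ov\la)$ is~$\cI_{\R}$.

The fiber of $\pr\colon\cI\to V^-_{\C}$ over~$\la$ is~$Z_{\la}$.
Since $h^-(b_0)>0$, there is a point $(b,\la)\in\cI_{\R}$ with $b$ generic and $\la\neq0$.
By Proposition~\ref{dim_prp}, the fiber of~$\pr$ has dimension at most $\dim U-p$ at this point.
Suppose $\pr$ is nowhere a submersion.
Its fibers then have dimension greater than $\dim U-p$ on the dense open subset
where its rank is maximal.
By the upper semi-continuity of the local fiber dimension, this is the case at every point,
which is a contradiction.

The critical points of~$\pr$ thus form a proper analytic subset of~$\cI$.
Since $\cI_{\R}$ is locally $\R^m\subset\C^m$, this subset meets~$\cI_{\R}$ in
a closed nowhere dense set.
At a point of~$\cI_{\R}$, the differential of~$\pr$ is the complexification of
the differential of $\pr|_{\cI_{\R}}$. This gives the first claim.
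The second holds because $\pr$ commutes with rescalings.
\end{proof}

\begin{crl}\label{cone_crl}
Under the assumptions of Proposition~\ref{submer_prp}, for every $v\in V_{\R}^-$
there exist $\ga\in V$ and $b\in\De_{\R}$ so that $v+\ga-\si\ga$ is a nonzero element of~$V_b^{1,1}$.
\end{crl}

\begin{proof}
The set $\pr(\cI_{\R})-\{0\}$ contains a nonempty open cone in~$V_{\R}^-$
and thus arbitrarily large balls.
The image of $(1-\si)V$ is a lattice of full rank in~$V_{\R}^-$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition~\ref{P3_prp}}}]
Let $b_0\in\mathcal U$.
The trace of~$\si$ on $H^{2,0}\oplus H^{0,2}$ is zero,
and its $(-1)$-eigenspace on $H^{1,1}$ has dimension $1+h^-(b_0)$.
By the Lefschetz formula, $\chi=h_d-2h^-(b_0)$.
If $h^-(b_0)=0$, the class of every real divisor is proportional to~$L$.
Otherwise, we apply Lemma~\ref{Ularge_lmm} and Corollary~\ref{cone_crl} with $v=0$.
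By~\ref{Lef_it}, $\Nm(\ga)$ is a line bundle defined over~$\R$ on a real surface
arbitrarily close to~$S_{b_0}$. Its class is not proportional to~$L$.
\end{proof}

\section{Real surfaces and curves on them}
\label{curves_sec}

\subsection{Surfaces through a link}
\label{surf_subs}

\begin{lmm}\label{surf_lmm}
Let $(X,\phi)$ be a real projective threefold, $H$ be a very ample line bundle defined over~$\R$,
and $\cN$ be a neighborhood of a link $\La\subset X^{\phi}$.
For every sufficiently large even~$n$, there is a smooth real surface $S=S_{b_0}$
in $|H^{\otimes n}|$ such that
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item\label{link_it} $S^{\phi}$ contains a link $\La'\in\cN$ isotopic to~$\La$;
\item\label{E8_it} $V$ contains a negative definite $E_8$ lattice~$M$ orthogonal to~$\si M$;
\item\label{odd_it} if $X^{\phi}\neq\eset$, then $S^{\phi}\neq\eset$ and
some $\ga_1\in V$ satisfies $\ga_1^2=-2$ and $\ga_1\cdot\si\ga_1=\pm1$.
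\end{enumerate}
In particular, $h^-(b_0)\ge8$.
\end{lmm}

\begin{proof}
Let $Q$ be the sum of the squares of a real basis of $H^0(X;H)$.
The affine variety $X_Q=X-Q^{-1}(0)$ contains~$X^{\phi}$.
By the Weierstrass theorem, its real regular functions are dense in $C^{\infty}(X^{\phi})$.
Choose $y\in X_Q-X^{\phi}$ and, if $X^{\phi}\neq\eset$, a point $x\in X^{\phi}-\La$.
Choose holomorphic coordinates~$z$ centered at each of these points, real in the case of~$x$.
There are real regular functions $P_0,P_1$ on~$X_Q$ so that
\begin{alignat*}{3}
P_0&=z_1^5+z_2^3+z_3^2+O(|z|^6), &\qquad P_1&=1+O(|z|) &\qquad&\hbox{near}~y,\\
P_0&=z_1^3+z_2^2+z_3^2+O(|z|^6), &\qquad P_1&=z_1+O(|z|^2) &\qquad&\hbox{near}~x.
\end{alignat*}
Let $R$ be the cube of the sum of the squares of real generators of the ideal of $\{x,y,\phi(y)\}$.
It vanishes to order at least~6 at these points and nowhere on~$\La$.

The normal bundle of~$\La$ in~$X^{\phi}$ has rank~2 and thus a nowhere zero section.
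There is therefore a smooth function~$f$ near~$\La$ with $f|_{\La}=0$ and without critical points.
Let $P_2$ be a real regular function approximating $(f-P_0)/R$ near~$\La$ and put
$$P=P_0+RP_2+\ve P_1, \qquad\ve>0.$$
If the approximation is close enough and $\ve$ is small,
the smooth part of $P^{-1}(0)\cap X^{\phi}$ contains a link close to~$\La$.

Near~$y$, we substitute $z=(\ve^{1/5}Z_1,\ve^{1/3}Z_2,\ve^{1/2}Z_3)$ and divide~$P$ by~$\ve$.
Near~$x$, we substitute $z=(\ve^{1/2}Z_1,\ve^{3/4}Z_2,\ve^{3/4}Z_3)$ and divide~$P$ by~$\ve^{3/2}$.
As $\ve\to0$, the resulting functions converge on compact sets to
$$Z_1^5+Z_2^3+Z_3^2+1 \qquad\hbox{and}\qquad Z_1^3+Z_1+Z_2^2+Z_3^2,$$
respectively.
The first zero set is the Milnor fiber of the $E_8$ singularity.
The second is fibered in conics over the $Z_1$-line, with nodal fibers over $0$ and~$\pm i$.
The vanishing spheres over the segments $[0,i]$ and $[0,-i]$ have square~$-2$,
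are interchanged by the conjugation, and meet transversally in one point.
For small~$\ve$, these configurations of spheres persist in $P^{-1}(0)$,
as do smooth real points near~$x$.
The spheres lie in small balls of~$X$ and so define vanishing classes.
The balls around $y$ and~$\phi(y)$ are disjoint.

Fix such an~$\ve$.
For all large even~$n$, $PQ^{n/2}$ is a real section of~$H^{\otimes n}$.
By Bertini's theorem, a general nearby real section defines a smooth surface.
It satisfies \ref{link_it}-\ref{odd_it}.
The last claim holds because $(1-\si)M\subset V^-$ is negative definite of rank~8.
\end{proof}

The next lemma is a real Lefschetz theorem of the kind proved in \cite[Section~1]{BW1}.

\begin{lmm}\label{lift_lmm}
Let $\al$ be a real Hodge class on a real projective threefold~$(X,\phi)$.
There exists a link $\La\subset X^{\phi}$ with the following property.
If $S\subset X$ is a smooth ample real surface and $S^{\phi}$ contains a link isotopic to~$\La$,
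then $\al$ lies in the image of $\io_*\colon H^2_G(S;\Z(1))\to H^4_G(X;\Z(2))$.
\end{lmm}

\begin{proof}
For a space~$F$ with the trivial $G$-action, there is a decomposition
$$H^4_G(F;\Z(2))=H^4(F\times\R\P^{\infty};\Z)=H^4(F;\Z)\oplus H^2(F;\Z_2)\oplus H^0(F;\Z_2),$$
natural in~$F$.
The first component of $\al|_{X^{\phi}}$ vanishes for dimensional reasons and
the last one by Definition~\ref{Hodge_dfn}.
Let $\La$ be a link Poincar\'e dual to the middle component.
If $S$ is as in the statement and $A=X-S$, then $\al|_{A^{\phi}}=0$.

The affine variety~$A$ has a $\phi$-invariant strictly plurisubharmonic exhaustion function
with a compact critical set.
By~\cite{Wasserman}, it can be taken to be Morse. Its indices are at most~3.
Thus, $A$ is equivariantly homotopy equivalent to a $G$-CW complex of dimension at most~3.
Since $G$ acts freely on the cells outside of the fixed locus, $H^4_G(A,A^{\phi};\Z(2))=0$.
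It follows that $\al|_A=0$.
The claim now follows from the Gysin sequence
$$H^2_G(S;\Z(1))\stackrel{\io_*}{\lra}H^4_G(X;\Z(2))\lra H^4_G(A;\Z(2)).\qedhere$$
\end{proof}

\begin{lmm}\label{adm_lmm}
Let $(X,\phi)$ be a simply connected real projective threefold with $X^{\phi}\neq\eset$
and $\La\subset X^{\phi}$ be a link.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The $\La$-admissible classes form one coset of $(1-\phi_*)H_2(X;\Z)$.
\item If $S\subset X$ is a smooth real surface with $\La\subset S^{\phi}$ and
$E$ is a rank~1 real bundle pair over~$S$ with $w_1(E^{\phi})$ dual to~$\La$,
then $\io_*\PD(c_1(E))$ is $\La$-admissible.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) An admissible class is obtained by doubling disks bounded by the components of~$\La$.
Adding a pair of conjugate components to the domain changes the class by any element
of $(1-\phi_*)H_2(X;\Z)$.
It remains to show that $u_*[\Si]$ lies in this subgroup if $u_*[\Si^{\tau}]=0$ in $H_1(X^{\phi};\Z_2)$.

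Cut~$\Si$ into two conjugate halves along fixed circles and crosscaps, as in \cite[Section~4.1]{GZ}.
The class $u_*[\Si]$ is then represented by $F-\phi F$ for a 2-chain~$F$ with
$$\partial F=\zeta+\sum_j(\xi_j+\phi\xi_j),$$
where $\zeta$ is a cycle in~$X^{\phi}$ representing $u_*[\Si^{\tau}]$
and $\xi_j$ is a path from a point~$x_j$ to~$\phi(x_j)$.
Choose a path $\xi_j'$ from~$x_j$ to~$X^{\phi}$ and a chain~$D_j$ with
$\partial D_j=\xi_j-\xi_j'+\phi\xi_j'$.
By assumption, $\zeta=2\zeta'+\partial F'$ for a cycle~$\zeta'$ and a chain~$F'$ in~$X^{\phi}$.
Choose a chain~$D$ in~$X$ with $\partial D=\zeta'$. Then
$$Z=F-F'-(D+\phi D)-\sum_j(D_j+\phi D_j)$$
is a cycle and $Z-\phi Z=F-\phi F$.

(2) Near~$S^{\phi}$, the pair~$E$ is isomorphic to the flat holomorphic bundle with
holonomy~$\pm1$ determined by~$E^{\phi}$.
A transverse real-analytic section of~$E^{\phi}$ thus extends to an invariant transverse section
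near~$S^{\phi}$.
Since $\phi$ acts freely on $S-S^{\phi}$, this germ extends to an invariant transverse section over~$S$.
Its zero set is a symmetric surface dual to~$c_1(E)$, with the fixed locus dual to~$w_1(E^{\phi})$.
\end{proof}

\subsection{Sections with prescribed real zeros}
\label{sections_subs}

In the next lemma, both the surface and the line bundle vary.

\begin{lmm}\label{sections_lmm}
Let $b_k\in U_{\R}$ be a sequence converging to $b\in U_{\R}$ and
$E_k$ be a holomorphic line bundle on~$S_{b_k}$ defined over~$\R$.
Suppose $t_k\to\infty$ and $c_1(E_k)/t_k$ converges to a K\"ahler class~$\ka$ on $S=S_b$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item For all large~$k$, $|E_k|$ contains a smooth connected real curve~$C_k$.
\item Suppose $S^{\phi}\neq\eset$, $w_1(E_k^{\phi})$ is dual to a link $\La'\subset S^{\phi}$
for all~$k$, and $\cN$ is a neighborhood of~$\La'$ in the space of links in~$X^{\phi}$.
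For all large~$k$, $C_k$ can then be chosen to be non-separating and with $C_k^{\phi}\in\cN$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) By the Kodaira-Spencer stability theorem, a K\"ahler form $\om\in\ka$ extends to a smooth family
of K\"ahler forms on the nearby surfaces.
If $\ka_k\to\ka$ are real $(1,1)$-classes on~$S_{b_k}$, their harmonic representatives
with respect to this family converge to~$\om$ in the $C^{\infty}$-topology.
They are thus K\"ahler forms for large~$k$.
In particular, $c_1(E_k)-K_{S_{b_k}}-4L$ is ample for large~$k$.
By the Kodaira vanishing theorem, $E_k\otimes L^{-1}$ is then 0-regular with respect to~$L$
and thus globally generated. Therefore, $E_k$ is very ample.
By Bertini's theorem, the real sections with smooth connected zero sets are dense among
all real sections.

(2) We normalize $dd^c$ so that multiplying a Hermitian metric by $e^{-\psi}$ adds $dd^c\psi$
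to its Chern form.
Let $N\subset S$ be a small invariant Stein tubular neighborhood of~$S^{\phi}$.
The family of the real loci is real-analytically trivial near~$b$.
By complexifying a trivialization, we obtain equivariant holomorphic open embeddings
$$j_k\colon N\lra S_{b_k}, \qquad j_k(S^{\phi})=S_{b_k}^{\phi},$$
which converge to the inclusion. We view~$N$ as a subset of each~$S_{b_k}$.

Choose a K\"ahler form $\om\in\ka$ with $\phi^*\om=-\om$.
It is exact on~$N$, because $\phi$ acts trivially on $H^2(N;\R)$.
Since $N$ is Stein, $\om|_N=dd^c\rho$ for a $\phi$-invariant function~$\rho$.
We can assume that $\rho|_{S^{\phi}}=0$.
Indeed, let $R$ be a real holomorphic function on~$N$ which is $C^2$-close to~$\rho$ on~$S^{\phi}$.
Extend $(\rho-R)|_{S^{\phi}}$ to a $C^2$-small invariant function~$r$ on~$S$ and
replace $(\om,\rho)$ by $(\om-dd^cr,\rho-\textnormal{Re}\,R-r)$.
By invariance, $d\rho$ then vanishes along~$S^{\phi}$.
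By strict plurisubharmonicity, the normal Hessian of~$\rho$ is positive.
The sets $N_{\de}$ of points near~$S^{\phi}$ with $\rho<\de$ thus form a basis of
neighborhoods of~$S^{\phi}$.

As in~(1), there are K\"ahler forms $\om_k\to\om$ on~$S_{b_k}$ in the classes $c_1(E_k)/t_k$.
After averaging, $\phi^*\om_k=-\om_k$.
The operator $dd^c$ maps $C^{\infty}(N)$ onto the Fr\'echet space of exact real $(1,1)$-forms.
By the open mapping theorem, $\om_k|_N=dd^c\rho_k$ for some invariant functions $\rho_k\to\rho$.
Let $h_k$ be an invariant Hermitian metric on~$E_k$ with Chern form~$t_k\om_k$.
The metric $e^{t_k\rho_k}h_k$ on $E_k|_N$ is flat, and its connection preserves~$E_k^{\phi}$.
Since $N$ retracts equivariantly onto~$S^{\phi}$, this identifies $E_k|_N$,
with its holomorphic structure and conjugation, with a fixed flat bundle~$\Xi$.
The holonomy of~$\Xi$ is $\pm1$ and is dual to~$\La'$. Under this identification,
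\begin{equation}\label{metric_e}
|\cdot|_{h_k}^2=e^{-t_k\rho_k}|\cdot|_{\Xi}^2.
\end{equation}

There is a smooth section of~$\Xi^{\phi}$ which vanishes transversally along~$\La'$ and has just one
other zero~$x_0$, a nondegenerate local minimum in a flat frame.
We approximate it by a real-analytic section~$f_0$ with the same 2-jet at~$x_0$.
Let $f_1$ be a real-analytic section which is positive at~$x_0$ in the same frame.
Choose $\de>0$ so that $N_{5\de}$ is relatively compact in~$N$ and
$f_0,f_1$ extend holomorphically over it.
For small $\nu>0$, the section $f=f_0+\nu f_1$ vanishes on~$S^{\phi}$ transversally
along a link in the interior of~$\cN$.
Near~$x_0$, its complex zero set is given by $y_1^2+y_2^2=-\nu'$ for some real holomorphic
coordinates and a small $\nu'>0$.
It thus contains a $\phi$-invariant circle in $N_{\de/2}-S^{\phi}$.
Both properties persist under small real holomorphic perturbations of $f|_{N_{\de/2}}$.

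Let $\chi$ be an invariant cutoff function which is supported in~$N_{4\de}$ and equals~1 on~$N_{3\de}$.
For large~$k$, $\rho_k\ge2\de$ on the support of~$\dbar\chi$, and the curvature of
$E_k\otimes K_{S_{b_k}}^{-1}$ is at least~$\om_k$.
By~\eqref{metric_e} and H\"ormander's estimate, there is a section $u_k$ of~$E_k$ with
$$\dbar u_k=\dbar(\chi f) \qquad\hbox{and}\qquad \int_{S_{b_k}}|u_k|^2_{h_k}\,\om_k^2\le Ce^{-2\de t_k},$$
where $C$ is independent of~$k$. After averaging, $u_k$ is invariant.
On~$N_{\de/2}$, $u_k$ is holomorphic and $\rho_k\le\de$.
By~\eqref{metric_e}, the integral of $|u_k|_{\Xi}^2$ over~$N_{\de/2}$ is at most $Ce^{-\de t_k}$.
The real holomorphic sections $\chi f-u_k$ of~$E_k$ thus converge to~$f$ on~$N_{\de/2}$,
with all derivatives on compact subsets.
By~(1), we can perturb them so that their zero sets~$C_k$ are smooth and connected.
For large~$k$, $C_k^{\phi}\in\cN$ and $C_k-C_k^{\phi}$ contains a $\phi$-invariant circle.
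The latter is impossible for a separating curve, as $\phi$ interchanges its two halves.
\end{proof}

\begin{prp}\label{realize_prp}
Let $(X,\phi)$ be a simply connected real Calabi-Yau threefold,
$L$ be a very ample line bundle defined over~$\R$, and $b_0\in U_{\R}$ with $h^-(b_0)>0$.
There exist $b\in U_{\R}$ arbitrarily close to~$b_0$ and $\la\in V_{\R}^-$ with $\la^2=-1$
such that the following holds.
Suppose $a$ is a K\"ahler class on~$X$, $s>0$, $s^2<a^2L$, and $E_k$ are rank~1 real bundle pairs
over~$S_b$ with
$$c_1(E_k)/t_k\lra\ka\equiv\io^*a+s\la$$
for some $t_k\to\infty$.
Then $\ka$ is a K\"ahler class on~$S_b$, and there exist $b_k\in U_{\R}$ converging to~$b$
so that $E_k$ is a holomorphic line bundle on~$S_{b_k}$ defined over~$\R$ for all large~$k$.
\end{prp}

\begin{proof}
By Lemma~\ref{CYlarge_lmm}, Proposition~\ref{submer_prp} applies.
The submersive locus of~$\pr$ projects onto a dense open subset of~$\De_{\R}$.
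It thus contains a point $(b,\la)$ with $b$ generic and $\la^2=-1$, as well as all points $(b,s\la)$.

Since $b$ is generic, the class of every curve $C\subset S_b$ has no component in~$V_{\Q}$.
Thus, $\ka\cdot C=a\cdot C>0$. Furthermore, $\ka^2=a^2L-s^2>0$.
By~\cite{DP}, a real $(1,1)$-class on a projective surface with these two properties is K\"ahler.

Let $w_k\in V^-_{\Q}$ be the second component of $c_1(E_k)$ in~\eqref{split_e}.
Since $w_k/t_k\to s\la$ and $\pr$ is a submersion at $(b,s\la)$,
there are points $(b_k,w_k/t_k)\in\cI_{\R}$ with $b_k\to b$.
Since $h^{2,0}(X)=0$, the class $c_1(E_k)$ is of type~$(1,1)$ on~$S_{b_k}$.
The claim now follows from~\ref{Lef_it}.
\end{proof}

\subsection{Proofs of the main theorems}
\label{proofs_subs}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{IHC_thm}}}]
Suppose first that $X$ is uniruled.
By the minimal model program over~$\R$, it is birational over~$\R$ to a Mori fiber space
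$f\colon X'\to Z$; see~\cite{Kollar}.
Let $A$ be an ample real divisor on~$Z$.
For large~$m$, the $\Q$-divisor $H'=-K_{X'}+mf^*A$ is ample.
The leading term of $K_{X'}H'^2$ in~$m$ is a negative multiple of
$(-K_{X'})^{3-\dim Z}(f^*A)^{\dim Z}$, and so $K_{X'}H'^2<0$.
The same inequality holds for the pull-back of~$H'$ to a resolution over~$\R$ and
thus for a nearby ample class.
The claim of the theorem is a birational invariant \cite[Section~2]{BW1}.
We can therefore assume that there is a very ample line bundle~$H$ on~$X$ defined over~$\R$
and that either $K_X$ is trivial or $K_XH^2<0$.

Let $\al$ be a real Hodge class and $\La$ be as in Lemma~\ref{lift_lmm}.
Choose $S=S_{b_0}$ as in Lemma~\ref{surf_lmm}.
By Lemma~\ref{CYlarge_lmm} or~\ref{Ularge_lmm}, we can assume that $L=H^{\otimes n}$ is large.
By Lemma~\ref{lift_lmm}, $\al=\io_*[E]$ for a rank~1 real bundle pair~$E$ over~$S$.
Write $c_1(E)=\io^*a+v$ as in~\eqref{split_e}; then $v\in V_{\Q}^-$.
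The image of~$\al$ in $H^4(X;\Q)$ is $a\cup L$ and is of type~$(2,2)$.
By the hard Lefschetz theorem, $a$ is of type~$(1,1)$.

Let $\ga\in V$ and $b\in\De_{\R}$ be as in Corollary~\ref{cone_crl}.
The first Chern class $\io^*a+v+\ga-\si\ga$ of $E\otimes\Nm(\ga)$ is of type~$(1,1)$ on~$S_b$.
By~\ref{Lef_it}, $[E]+\Nm(\ga)$ is the equivariant class of a real divisor on~$S_b$.
The equivariant class of this divisor in~$X$ is
$$\io_*[E]+\Nm(\io_*\ga)=\al.\qedhere$$
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{curves_thm}}}]
We can assume that $H$ is very ample and $\cN$ is open.
Choose $L=H^{\otimes n}$ and $b_0$ as in Lemma~\ref{surf_lmm} and then $b$ and~$\la$ as in
Proposition~\ref{realize_prp}, with $b$ so close to~$b_0$ that $S=S_b$ still satisfies
\ref{link_it}-\ref{odd_it}.
By the Lefschetz theorem, $S$ is simply connected and $H_2(S;\Z)$ surjects onto $H_2(X;\Z)$.
By~\ref{w1_it}, there is a rank~1 real bundle pair~$E_0$ over~$S$ with $w_1(E_0^{\phi})$ dual to~$\La'$.
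Each element of~$\cK$ equals $\PD(a\cup L)$ for a unique K\"ahler class~$a$.
We choose $c>0$ so that $2c<a^2L$ for all of these classes.

Suppose the claim fails for some $\ve>0$.
There is then a sequence $(t_k,B_k,g_k)$ of triples as in the statement, with $t_k\to\infty$,
for which no curve exists.
After passing to a subsequence,
$$B_k/t_k\lra\PD(a\cup L)\in\cK \qquad\hbox{and}\qquad g_k/t_k^2\lra x\in[\ve,c].$$
By Lemma~\ref{adm_lmm}, there are pairs $E_k'=E_0\otimes\Nm(\ga_k')$ with $\io_*\PD(c_1(E_k'))=B_k$.
Write
$$\be_k\equiv c_1(E_k')=\io^*a_k+v_k$$
as in~\eqref{split_e}. Then $a_k/t_k\to a$.
The classes $v_k\in V_{\Q}^-$ have bounded denominators and so lie in finitely many cosets
of the lattice $\Ga=(1-\si)V$.
After passing to a subsequence and changing~$\ga_k'$ by elements of~$V$,
we can assume that $v_k=v$ for all~$k$.

Since $K_S=L|_S$, the number $\be_k^2+\be_k\cdot L$ is even. Define $m_k\in\Z$ by
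\begin{equation}\label{genus_e}
2g_k-2=\be_k^2+\be_k\cdot L+2m_k.
\end{equation}
Then $-2m_k/t_k^2$ converges to $s^2\equiv a^2L-2x$, and $0<s^2<a^2L$.

We next solve~\eqref{quad_e} over every~$\Z_{\ell}$.
For $\ga\in V$ and $w=v+\ga-\si\ga$,
$$F(\ga)\equiv\frac{w^2-v^2}2=2v\cdot\ga+\ga^2-\ga\cdot\si\ga,
\qquad v\cdot\ga=\be_k\cdot\ga\in\Z.$$
By~\ref{odd_it}, $F(\ga_1)$ is odd, while $F(0)=0$.
Choose $\ga_0\in\{0,\ga_1\}$ so that $F(\ga_0)-m_k$ is even.
Since the lattice~$M$ in~\ref{E8_it} is unimodular, there is $\mu_0\in M$ with
$(v+\ga_0-\si\ga_0)\cdot\mu=\mu_0\cdot\mu$ for all $\mu\in M$.
Since $M$ is orthogonal to~$\si M$,
$$F(\ga_0+\mu)=F(\ga_0)+(\mu+\mu_0)^2-\mu_0^2 \qquad\forall~\mu\in M\otimes\Z_{\ell}.$$
The lattice~$M$ is even and represents all negative even integers.
By compactness, $M\otimes\Z_{\ell}$ represents all elements of~$2\Z_{\ell}$.
Thus, $F$ takes the value~$m_k$ on $V\otimes\Z_{\ell}$.

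By Theorem~\ref{circle_thm}, there are $\ga_k''\in V$ so that $w_k=v+\ga_k''-\si\ga_k''$
solves~\eqref{quad_e} and $w_k/t_k\to s\la$.
Let $E_k=E_k'\otimes\Nm(\ga_k'')$. Then $c_1(E_k)=\io^*a_k+w_k$ and $w_1(E_k^{\phi})$ is dual to~$\La'$.
By Proposition~\ref{realize_prp} and Lemma~\ref{sections_lmm}, for large~$k$ there is
a smooth connected non-separating real curve $C_k\subset S_{b_k}$ dual to $c_1(E_k)$
with $C_k^{\phi}\in\cN$.
Its class in~$X$ is~$B_k$, because $\ga_k''-\si\ga_k''\in V$.
By~\eqref{quad_e}, \eqref{genus_e}, and the adjunction formula, its genus is~$g_k$.
This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{quintic_thm}}}]
We take $L=\cO_X(1)$; then $p=4$.
The real locus~$X^{\phi}$ is nonempty and thus Zariski dense in~$X$.
The section by the tangent hyperplane at a general real point therefore has just one singular point,
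which is a real node.
In real holomorphic coordinates, the nearby members of a general real pencil through it are given by
$$\pm z_1^2\pm z_2^2\pm z_3^2=\nu.$$
The conjugation acts on the vanishing sphere with degree~$(-1)^j$, where $j$ is the number of
signs on the left-hand side that differ from the sign of~$\nu$.
This number is odd for one of the two signs of~$\nu$.
We thus obtain $b_0\in U_{\R}$ and $\de\in V^-$ with $\de^2=-2$.
In particular, $h^-(b_0)\ge1$ and the lattice $\Ga=V^-$ has rank at least~5.
Let $b$ and~$\la$ be as in Proposition~\ref{realize_prp} and $S=S_b$.
This quintic surface is simply connected and has real points.
The lattice $V$ is the orthogonal complement of $L=K_S$ in $H^2(S;\Z)$.
It is even and has discriminant~$\pm5$.

Suppose the claim fails for a sequence $(d_k,g_k)$ with $d_k\to\infty$ and
$g_k/d_k^2\to x\in[\ve,1/10-\ve]$.
The class~$L$ is primitive, so that $\ga\cdot L=1$ for some $\ga\in H^2(S;\Z)$.
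The anti-invariant classes $L$ and $\ga-\si\ga$ have degrees 5 and~2.
There are thus anti-invariant integral classes
$$\be_k=\frac{d_k}5L+v_k, \qquad v_k\in\frac15\Ga.$$
As in the previous proof, we can assume that $v_k=v$ for all~$k$.
Define $m_k\in\Z$ by~\eqref{genus_e}.
With $t_k=d_k$ and $a=L/5$, the sequence $-2m_k/t_k^2$ converges to
$s^2\equiv 1/5-2x$, and $0<s^2<a^2L$.

Suppose for the moment that \eqref{quad_e} is solvable over every~$\Z_{\ell}$.
Theorem~\ref{circle_thm} then provides solutions $w_k\in v+\Ga$ with $w_k/d_k\to s\la$.
By~\ref{c1_it}, $d_kL/5+w_k$ is the first Chern class of a rank~1 real bundle pair.
Proposition~\ref{realize_prp} and Lemma~\ref{sections_lmm}(1) then give
smooth connected real curves of degree~$d_k$ and genus~$g_k$ for large~$k$, which is a contradiction.
It remains to show that the function
$$F(u)=v\cdot u+\frac12u^2$$
takes every value in~$\Z_{\ell}$ on $\Ga_{\ell}\equiv\Ga\otimes\Z_{\ell}$.
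We use the classification of $\ell$-adic lattices in \cite[Sections~92,93]{OMeara}.

Suppose $\ell$ is odd. Then $\Ga_{\ell}$ is an orthogonal summand of $V\otimes\Z_{\ell}$,
and so its discriminant has valuation at most~1.
It thus has a unimodular summand of rank at least~4 and contains a hyperbolic plane.
On this plane, $F$ has the form $(y_1+c_1)(y_2+c_2)-c_1c_2$ with $c_1,c_2\in\Z_{\ell}$
and takes every value.

Suppose $\ell=2$. Then $v\in\Ga_2$, and it is sufficient to consider $q(u)=u^2/2$.
Since $\Ga_2$ is an eigenlattice of an involution of an even unimodular lattice,
it is an orthogonal sum $\Ga'\oplus\Ga''(2)$.
Here $\Ga'$ is even unimodular, $\Ga''$ is unimodular, and $\Ga''(2)$ is $\Ga''$ with its form doubled.
If $\Ga'$ contains a hyperbolic plane, then $q=y_1y_2$ on it and we are done.
There are two other cases.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item $\Ga'=0$. Then $\Ga''$ has rank at least~5 and splits off a hyperbolic plane,
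on which $q=2y_1y_2$.
Since $q(\de)=-1$, $q$ takes an odd value on the orthogonal complement.
Thus, $q$ takes every value.
\item $\Ga'$ has rank~2 and $q|_{\Ga'}=y_1^2+y_1y_2+y_2^2$.
This form takes all odd values.
If $\Ga''$ is odd, then $q$ takes an odd value on~$\Ga''(2)$ and thus all even values on~$\Ga_2$.
If $\Ga''$ is even, its rank is at least~4.
It then contains a hyperbolic plane, on which $q=2y_1y_2$ takes all even values.\qedhere
\end{enumerate}
\end{proof}

\end{document}
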